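\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fib}{\operatorname{fib}}

\title{The number of knotted spheres in a fixed codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a prime $p$ and a codimension $q\geq 3$. We prove that the groups of
smooth knots $S^n\subset S^{n+q}$, for $n\leq N$, have total $p$-rank
$\exp(\Theta(\log^3N))$. The same law holds for the homotopy groups of every
homogeneous space of classical type other than a torus.

Both statements follow from one theorem on spaces built from spheres by
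fibrations: if the Bousfield--Kuhn functors of such a space have nonzero
Morava $K$-theory at all large heights, then its homotopy groups grow at this
rate.
\end{abstract}

\maketitle

\section{Introduction}

In 1963, Zeeman \cite{Zee} showed that piecewise linear spheres do not knot in
codimension $q\geq3$. Smooth spheres do. Haefliger \cite{Hae} showed that the
isotopy classes of smooth embeddings $S^n\subset S^{n+q}$ form an abelian group
$C_n^q$, and he expressed this group in terms of homotopy theory. Let $G_q$ be
the space of degree one self-maps of $S^{q-1}$, and let $G_\infty$ be the union
of the $G_q$.

\begin{thm}[Haefliger \cite{Hae}]\label{hae}
Let $q\geq3$, and let $X_q$ be the homotopy fiber of
$G_q/SO(q)\to G_\infty/SO$. Then $C_n^q\cong\pi_nX_q$ for all large $n$. This
group is finitely generated, of rank at most one.
\end{thm}

This is the analogue for embeddings of the description of exotic spheres by
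Kervaire and Milnor \cite{KM}. Wang and Xu \cite{WX} begin their work on the
61-stem by asking for the number of smooth structures on a sphere. We take up
the corresponding question for knots.

\begin{question}
In a fixed codimension, how many smooth knots are there?
\end{question}

Computations of individual groups, such as that of \cite{WX}, reach only
finitely many dimensions. We determine the order of growth. For a finitely
generated abelian group $A$, write $\operatorname{rk}_pA=\dim A\otimes\F_p$.

\begin{thm}\label{knots}
For every prime $p$ there is a constant $\kappa>0$ with the following property.
For every $q\geq3$ there is a constant $\kappa'$ such that, for all large $N$,
$$\exp(\kappa\log^3N)\leq\sum_{n\leq N}\operatorname{rk}_pC_n^q
\leq\exp(\kappa'\log^3N).$$
\end{thm}

The upper bound follows from work of Burklund and Senger \cite{Bur}. We prove
the lower bound. Its largest summand is at least $1/N$ of the sum, so we have
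the following corollary.

\begin{cor}
Let $q\geq3$. There is a constant $\kappa>0$ such that, for every large $N$ and
some $n\leq N$, there are at least $\exp\exp(\kappa\log^3N)$ pairwise
non-isotopic smooth knots $S^n\subset S^{n+q}$ of finite order.
\end{cor}

For a pointed space $X$, put
$r_X(N)=\sum_{2\leq n\leq N}\operatorname{rk}_p\pi_nX$. We call a compact
connected Lie group \emph{classical} if its Lie algebra has no exceptional
simple factor.

\begin{thm}\label{homog}
Let $H\subset G$ be classical groups, and suppose that $G/H$ is not a torus or
a point. Then $r_{G/H}(N)=\exp(\Theta(\log^3N))$ at every prime.
\end{thm}

This includes the nonabelian classical groups and their Stiefel, Grassmann and
flag manifolds, at the primes where they do not split as products of spheres
as well as at those where they do.

\begin{rem}
Neither theorem can be read off from the sizes of the other terms in an exact
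sequence. The homotopy groups of $G_q$, $SO(q)$ and $G_\infty$ all turn out to
grow at this same rate, so one has to rule out cancellation among them. We do
this with an invariant that is additive in fibrations.
\end{rem}

\begin{rem}
Our bounds concern sums over $n\leq N$, and they do not locate the large
groups. In particular, we do not settle the conjecture of \cite{WX} that lists
the spheres with a unique smooth structure. We also do not treat arbitrary
finite complexes.
\end{rem}

Section 2 reviews earlier work and reduces both theorems to Theorem
\ref{main}. Section 3 divides the proof of that theorem into three steps.
Step 1 occupies Sections 4 and 5. Sections 6 through 8 develop the tools for
the other two steps, which are completed in Section 9. An Euler characteristic
is computed in the Appendix, which is Section 10.

\section{The size of homotopy groups}

From now on everything is localized at $p$.

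Burklund \cite{Bur} proved that the $p$-rank of the $n$-th stable stem is at
most $\exp(O(\log^3n))$. In the appendix to that paper, Burklund and Senger
proved the same bound for $\pi_nS^m$, improving exponential bounds of Henn and
of Boyde \cite{Boy}. The classical lower bounds come from periodic families,
and they give $r_X(N)$ only linear growth. Burklund, Hahn, Levy and Schlank
\cite{BHLS} have since disproved the telescope conjecture, and have announced
that telescopes have infinitely generated homotopy groups.

The idea of comparing the sphere with the Thom spectra $y(r)$, and of reading
their homotopy from a triple loop space, is due to Mahowald, Ravenel and
Shick \cite{MRS}. Burklund \cite{Bur} showed that their conjectures would make
his stable upper bound sharp. We start from the same spectra. We work in a
finite range of degrees, where those conjectures are not needed.

\begin{defn}
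Let $\mathcal{C}$ be the smallest class of pointed spaces that is closed under
homotopy fibers and contains
\begin{enumerate}
\item the odd spheres, $QS^0$ and the infinite orthogonal group $O$;
\item the spaces with finitely many nonzero homotopy groups, all finitely
generated.
\end{enumerate}
A space $X$ is \emph{resolvable} if $\Omega^aX\in\mathcal{C}$ for some $a$.
\end{defn}

If two terms of a fibration are resolvable, then so is the third. Hence even
spheres are resolvable, by the fibration
$S^{2m-1}\to\Omega S^{2m}\to\Omega S^{4m-1}$, and so are the classical groups.
So is $G_q$, which fibers over $S^{q-1}$ with fiber a component of
$\Omega^{q-1}S^{q-1}$. So is $G_\infty$, which is a component of $QS^0$. Thus
$X_q$ and $G/H$ are resolvable. Since $\operatorname{rk}_p$ is subadditive in
exact sequences, \cite{Bur} gives $r_X(N)\leq\exp(O(\log^3N))$ for every
resolvable $X$.

Let $\Phi_t$ be the Bousfield--Kuhn functor at height $t$ \cite{Bou,Ku1}. It
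takes fibrations to cofiber sequences, it kills spaces with finitely many
nonzero homotopy groups, and $\Phi_t\Omega^\infty D=L_{T(t)}D$.

\begin{thm}\label{main}
Let $X$ be resolvable, and suppose that $K(t)_*\Phi_tX\neq0$ for all large
$t$. Then $r_X(N)\geq\exp(\kappa\log^3N)$ for all large $N$, where $\kappa>0$
depends only on $p$.
\end{thm}

To check the hypothesis, let $\bar E=E_t/(u_1,\dots,u_{t-1})$, where $E_t$ is
Morava $E$-theory. Then $\bar E_0$ is a discrete valuation ring, and
$\bar E^*$ vanishes on $K(t)$-acyclic spectra. When both lengths are finite,
put
$$\chi(X)=\operatorname{length}\bar E^0\Phi_tX
-\operatorname{length}\bar E^1\Phi_tX.$$
This is additive in fibrations. We prove the following in the Appendix.

\begin{prop}\label{euler}
The number $\chi(S^{2m+1})$ is defined and equals $m\chi_t$, where
$\chi_t=\pm\prod_{i=1}^{t-1}(p^i-1)$.
\end{prop}

It follows that $\chi(S^d)=\lfloor d/2\rfloor\chi_t$ for all $d$.

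\begin{proof}[Proof of Theorem \ref{knots}]
Let $t\geq2$. The groups $\bar E^*\Phi_t$ of $G_q$ and of $SO(q)$ have finite
length, by Proposition \ref{euler}. Those of $SO$ vanish, since $ko$ is
$T(t)$-acyclic. Those of $G_\infty$ are the groups $\bar E^*$ of the sphere
spectrum, which have infinite length. Hence $\bar E^*\Phi_tX_q\neq0$. Now
apply Theorems \ref{hae} and \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
The standard sphere fibrations show that $\chi(G)/\chi_t$ is the number of
positive roots of $G$, and likewise for $H$. Choose maximal tori
$T_H\subset T_G$. If $\chi(G/H)=0$, then $H/T_H$ and $G/T_G$ have the same
dimension, so $H$ acts transitively on $G/T_G$. Then $T_G$ acts transitively on
$G/H$, which is therefore a torus or a point. In all other cases
$\chi(G/H)\neq0$, and Theorem \ref{main} applies.
\end{proof}

\section{Intuition and the proof of Theorem \ref{main}}

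\begin{notation}
Fix $X$ as in Theorem \ref{main}, and let $t$ be large. Implied constants
depend only on $p$ and $X$. Put
$$\nu=2p^t-2,\quad w=p^{t-1},\quad c=p^{3t},\quad e=c^3(\nu+7),\quad
g=2p^{12t}.$$
Write $K=K(t)$ and $\Phi=\Phi_t$. Let $k=k(t)$ be the connective cover of $K$,
and let $W$ be the $(c^2+1)$-skeleton of a minimal cell structure on $k$. The
letter $v$ always denotes a class or a map of degree $\nu$; for $k$ it is
$v_t$. Homology is reduced, and fractional indices are rounded up.

For a pointed space $U$, let $U\langle m\rangle$ be its $m$-connected cover,
and put
$$\Gamma_iU=\Sigma^\infty\Sigma^i\Omega^i(U\langle 2i\rangle).$$
We call $i$ the \emph{level}. Evaluation gives
$\sigma:\Gamma_iU\to\Gamma_{i-1}U$. For a spectrum $D$, the counit gives
$\varepsilon:\Gamma_i\Omega^\infty D\to D$, and
$\varepsilon\sigma=\varepsilon$.
\end{notation}

Choose $U=\Omega^aX$ to be the loop space of a member of $\mathcal{C}$. It
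suffices to prove the theorem for $U$. We estimate one quantity in two ways.

\medskip\noindent
\textbf{Step 1.} We construct a spectrum $T$ with a self-map $v$. It has only
$p^{O(t^2)}$ cells in dimensions up to $p^{14t}$, but in the same range it has
$p^{\Omega(t^3)}$ long $v$-towers in homotopy. The precise statement is
Theorem \ref{T}.

\medskip\noindent
\textbf{Step 2.} We show that the $T$-homology classes which survive many
evaluations and many multiplications by $v$ are controlled by the homotopy
groups of $U$.

\begin{thm}\label{upper}
There are $a\leq c/8$ and $b\leq c^2/2$ such that, for every
$d\leq wg+c^2$, the image of $\sigma^av^b$ on
$\pi_d(T\wedge W\wedge\Gamma_cU)$ has length at most
$p^{O(t^2)}r_U(p^{14t})$.
\end{thm}

\noindent
\textbf{Step 3.} We show that a single periodic class of $U$ produces many
such classes.

\begin{thm}\label{lower}
There is a $d\leq wg+c^2$ such that, for all $a\leq c/8$ and $b\leq c^2/2$,
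the image of $\sigma^av^b$ on $\pi_d(T\wedge W\wedge\Gamma_cU)$ has length at
least $p^{t^3/40}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
The two theorems give $r_U(p^{14t})\geq p^{t^3/50}$ for all large $t$. The
function $r_U$ is nondecreasing.
\end{proof}

\begin{rem}
Here is the intuition. A spectrum $D$ can be recovered from the suspension
spectrum of $\Omega^\infty D$ after $v_t$-periodic localization
\cite{Bou,Ku1}. Steps 2 and 3 use a version of this fact in which nothing is
inverted. The price is a bounded number of evaluations and a bounded power of
$v$. The height $t$ is proportional to $\log N$, so both bounds must be
explicit.
\end{rem}

\section{A ring spectrum}

We recall some facts from \cite{MRS}. By theorems of Mahowald and Hopkins,
$H\F_p$ is the Thom spectrum of a double loop map on $\Omega^2S^3$. Looping the
James--Hopf map gives a fibration
$$\Omega J_{p^r-1}S^2\longrightarrow\Omega^2S^3\longrightarrow
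\Omega^2S^{2p^r+1},$$
and $y(r)$ is the Thom spectrum over the fiber. Its homology is the subalgebra
of the dual Steenrod algebra generated by the Milnor generators of degree less
than $2p^r-1$.

Put $A_r=\Sigma^\infty_+\Omega^3S^{2p^r+1}$. This is the free $E_3$-algebra on
$S^{2p^r-2}$, so it is graded by weight. The fibration makes $y(r)$ an
$E_1$-algebra over the $E_2$-ring $A_r$, and
$y(r)\otimes_{A_r}S^0=H\F_p$.

The spectrum $BP$ is an $E_2$-ring \cite{BM}, and
$\bigvee_{l\geq0}S^{l\nu}$ is a graded $E_2$-ring \cite{Lur}. Let $BP[v]$ be
their smash product. Define the \emph{excess} of a cell of weight $l$ and
dimension $d$ to be $d-l\nu$.

\begin{lem}
There are maps of graded $E_2$-rings $A_t\to M'\to M\to BP[v]$ taking the
generator of $A_t$ to $v$, where $M'_0=M_0=S^0$ and, for $l\geq1$, the spectra
$M'_l$ and $M_l$ are the skeleta of $\Sigma^{l\nu}BP$ of excess $3l-3$ and
$7l-3$.
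\end{lem}

\begin{proof}
We use cellular $E_2$-algebras as in \cite{GKR}. The double bar construction
of $A_t$ is $\Sigma^\infty_+\Omega S^{\nu+3}$. So $A_t$ is built from one
$E_2$-cell in each weight $l\geq1$, of excess $2l-2$. These cells and the
homotopy of $BP[v]$ are even, so the map $A_t\to BP[v]$ exists.

Let $C\geq3$, and let $A\to BP[v]$ be a map whose source is built from
$E_2$-cells of excess at most $Cl-3$ in weight $l$. Suppose that we have
attached further $E_2$-cells in the weights $l'<l$, of excess at most
$Cl'-2$. The configuration space of $r$ points in the plane has homotopy
dimension $r-1$. So products of $r\geq2$ cells contribute excess at most
$Cl-2r+(r-1)\leq Cl-3$ in weight $l$. Hence the weight $l$ part maps to the
skeleton of excess $Cl-3$. Attaching $E_2$-cells along the fiber of this map
makes it an equivalence, and the new cells have excess at most $Cl-2$. Carry
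this out for all $l$, first with $C=3$ and then with $C=7$.
\end{proof}

\begin{defn}
Put $R=y(t)\otimes_{A_t}M$.
\end{defn}

This is an $E_1$-algebra over $M$, so $v$ is central. Filtering $M$ by weight
gives a filtration of $R$ with associated graded $H\F_p\wedge M$. Thus
$\pi_*R$ is even, $p=0$ in $\pi_0R$, and $v$ is not a zero divisor. By
evenness there is a unital map $MU\to R$, so complex bundles have natural
Thom classes. Let $\lambda$ be the canonical line bundle on $\C P^\infty$.

\begin{lem}\label{pseries}
There is an orientation $x$ of $R$ for which the Euler class of $\lambda^p$ is
$v\,u\,x^{p^t}$, where $u$ is a unit of $R^*(\C P^\infty)$.
\end{lem}

\begin{proof}
Choose $x$ in the even ring $R'=y(t)\otimes_{A_t}M'$, and write the Euler
class as $\sum a_ix^i$ with $a_i\in\pi_{2i-2}R'$. We have $a_1=p=0$, and
$a_i=0$ for $1<i<p^t$ for degree reasons.

The map $y(t)\to R'$ is an isomorphism on homotopy through degree $\nu$. The
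homology of $y(t)$ shows that the first $k$-invariant is the Milnor operation
$Q_t$. Since $Q_t$ takes the generator of $H^1(BC_p)$ to $x^{p^t}$, the class
$vx^{p^t}$ vanishes in the $\tau_{\leq\nu}R'$-cohomology of $BC_p$. By the
Gysin sequence, $a_{p^t}$ is a nonzero multiple of $v$.

It remains to show that a class of positive degree in $R'$ becomes divisible
by $v$ in $R$. Its leading term has some weight $l\geq1$ and excess at most
$3l-3$. Every element of $H_*M$ in the same degree and of weight $l'\geq l$
has excess at most $3l'-3$. Such an element is divisible by $v$: this is clear
for $l'=1$, and $3l'-3\leq7(l'-1)-3$ for $l'\geq2$. So we may divide one
weight at a time.
\end{proof}

In what follows, $\Lambda$ denotes either $R$ or $k$. Lemma \ref{pseries}
holds for $k$ as well.

\begin{lem}\label{ring}
\begin{enumerate}
\item We have $vx^{p^t}=0$ in $\Lambda^*(BC_p)$.
\item We have $v=0$ in $\Lambda\wedge H\Z$ and in $\Lambda\wedge ku$.
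\item On the $\Lambda$-module $\Lambda\wedge(BC_p^{\,n})_+$, the map $v^{2n}$
factors through a finite free module with generators in degrees at most
$2np^t$.
\item The ring $\Lambda[v^{-1}]\wedge K(i)$ is nonzero exactly when $i=t$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because $\lambda^p$ is trivial on $BC_p$.

For (2), compare the two orientations. Since $p=0$, the second one gives
$\lambda^p$ the Euler class $0$ or $\beta^{p-1}y^p$, where $y$ is that
orientation. This is a unit multiple of $vx^{p^t}$. As $t\geq2$, it follows
that $\beta^{p-1}=0$ in the second case, and then that $v=0$ in both.

For (3), note that $\Lambda\wedge BC_{p+}$ is the fiber of cap product with
$vux^{p^t}$ on $\Lambda\wedge\C P^\infty_+$. The fiber of cap product with
$x^{p^t}$ is free on generators of degree less than $2p^t$. It maps to
$\Lambda\wedge BC_{p+}$, and the cofiber is a fiber of $v$, on which $v^2$ is
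null. This proves the case $n=1$. Now iterate.

For (4), consider the least $n$ such that the Euler class of $n\lambda$
vanishes on $BC_p$. It is $p^t$ over a nonzero $\Lambda[v^{-1}]$-algebra, and
it is $p^i$ over a nonzero $K(i)$-algebra. So the ring vanishes for
$i\neq t$, including $i=\infty$. It is nonzero for $i=t$, because the Morava
$K$-theories detect nonzero ring spectra \cite{HS}.
\end{proof}

\section{The spectrum $T$}

Let $\bar M$ be the quotient of $M$ by the part of weight at least $c^3$, and
put $\bar R=y(t)\otimes_{A_t}\bar M$. This is an $R$-module with homotopy in
degrees $0$ through $e$. The map $R\to\bar R$ is an isomorphism on homotopy
below degree $c^3\nu$.

We may regard $\bar M$ as a local system of spectra on $\Omega^2S^{2p^t+1}$,
and pull it back to $\Omega^2S^3$. Then $\bar R$ is the Thom spectrum over
$\Omega^2S^3$ with coefficients in this system.

\begin{defn}
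Let $T$ be the Thom spectrum with the same coefficients over
$\Omega J_{p^{12t}-1}S^2$. Multiplication by $v$ on $\bar M$ gives a self-map
$v$ of $T$.
\end{defn}

Write $A=A_{12t}$, and let $A(l)$ be its summand of weight $l$. For $l\geq1$,
the cells of $A(l)$ lie in dimensions $l(g-2)$ through $lg-2$. The spectrum
$T$ is an $A$-module, the map $v$ is $A$-linear, and
$T\otimes_AS^0=\bar R$.

\begin{thm}\label{T}
\begin{enumerate}
\item The spectrum $T$ has a filtration whose quotients are $p^{O(t^2)}$
nonnegative suspensions of $y(12t)$.
\item Put $F^lT=\tau_{\geq l(g-2)}T$. For $l\leq w$ there is an equivalence
$$F^lT/F^{l+1}T\simeq\bar R\wedge A(l),$$
compatible with $v$.
\item The $R$-module $R\wedge A(w)$ is free. In some degree it has at least
$p^{t^3/40}$ generators.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), filter $\bar M$ by weight. The quotients are constant local systems.
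Together they have $p^{O(t^2)}$ cells, since $BP$ has $\exp(O(\log^2n))$ cells
through dimension $n$.

For (2), note that $A(l)$ is $l(g-2)$-connective. So $F^\bullet T$ is a
filtered module over $A$, where $A$ is filtered by weight. Applying
$-\otimes_AS^0$ gives a filtration $F^\bullet\bar R$ in which $F^l\bar R$ is
$l(g-2)$-connective. The map $T\to\bar R$ is an isomorphism on homotopy below
degree $g-2$, and $e<g-3$. Hence $\operatorname{gr}^0T=\bar R$ and
$F^1\bar R=0$.

The action of $A$ gives maps $\bar R\wedge A(l)\to\operatorname{gr}^lT$.
Suppose that they are equivalences below weight $l$, and that $F^l\bar R=0$.
The cofiber of the map in weight $l$ is then
$$\operatorname{gr}^l\bar R\simeq\Sigma F^{l+1}\bar R.$$
This has no homotopy in degrees up to $(l+1)(g-2)$. But $\bar R\wedge A(l)$
has no homotopy above degree $lg+e-2$, and $\operatorname{gr}^lT$ has none
above degree $(l+1)(g-2)-1$. Since $2l+e<g-2$, the cofiber has no homotopy in
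higher degrees either. So it vanishes, and the induction continues. The
equivalences are natural in the local system, so they commute with $v$.

For (3), the dimensions of the cells of $A(w)$ differ by at most
$2w-2<\nu-1$, and $R$ agrees with $H\F_p$ below degree $\nu$. So every
homology class of $A(w)$ lifts to $R_*A(w)$.

By Cohen's computation \cite{CLM}, $H_*A$ contains a polynomial algebra on the
bottom class $\iota$ and on $s$ generators of weight $p^s$, for each
$s\geq1$. For odd $p$ these are $Q_2^s\iota$ and the classes
$\beta Q_1^j\beta Q_2^{s-j}\iota$ with $0<j<s$, in lower indexing. For $p=2$
take $Q_1^jQ_2^{s-j}\iota$ with $0\leq j<s$. Consider the monomials in the
generators with $s\leq t/2$, with all exponents less than $p^{t/4}$. There are
$p^{(1/32+o(1))t^3}$ of them. Each has weight at most $w$, and a power of
$\iota$ brings it to weight exactly $w$. The results lie in fewer than $2w$
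degrees.
\end{proof}

\section{Looping and evaluation}

The first lemma is a form of Ganea's splitting.

\begin{lem}\label{exact}
Let $U'\to U\to U''$ be a fibration, and let $E$ be a spectrum. If a class in
$E_*(\Sigma\Omega U)$ vanishes in $E_*(\Sigma\Omega U'')$, then its evaluation
in $E_*U$ comes from $E_*U'$.

Consequently, if $\xi\in E_*\Gamma_iU$ vanishes in $E_*\Gamma_iU''$, then
$\sigma\xi$ comes from $E_*\Gamma_{i-1}U'$.
\end{lem}

\begin{proof}
The composite $\Omega U''\to U'\to U$ has a canonical null-homotopy. This gives
a map $\Sigma\Omega U''\to U/U'$, natural in the fibration. For the fibration
$*\to U\to U$ it is evaluation. So the composite
$\Sigma\Omega U\to U\to U/U'$ factors through $\Sigma\Omega U''$, which proves
the first claim.

For the second, apply the first to the $(i-1)$-fold loops on
$U\langle2i\rangle\to U''\langle2i\rangle$. The fiber of this map is
$(2i-1)$-connected, so it maps to $U'\langle2i-2\rangle$.
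\end{proof}

For the rest of this section, $E$ is a connective $\Lambda$-module. Put
$\Delta=2p^t$. For a spectrum $H$, write
$$L_i(H)=E_*(\Sigma^i\Omega^i\Omega^\infty H).$$
As before, we have maps $\sigma:L_i(H)\to L_{i-1}(H)$ and
$\varepsilon:L_i(H)\to E_*H$. The next lemma is an effective form of the
vanishing of Tate spectra in Morava $K$-theory \cite{GS}.

\begin{lem}\label{susp}
Let $Y$ be the $m$-fold suspension of a connected space, and let
$\Delta\leq i\leq m$. Then $\sigma^\Delta v$ annihilates the kernel of
$\varepsilon$ on $L_i(\Sigma^\infty Y)$.
\end{lem}

\begin{proof}
Write $Y=\Sigma^iY'$. The Snaith splitting
$\Sigma^\infty QY'\simeq\bigvee_r(Y'^{\wedge r})_{h\Sigma_r}$ is natural
\cite{Ku2}, and $\varepsilon$ is the projection to the summand $r=1$. On the
$r$-th summand, $\sigma^\Delta$ is induced by the diagonal
$S^\Delta\to S^{\Delta\rho}$, where $\rho$ is the permutation representation.

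Let $r\geq2$. By the transfer, we may replace $\Sigma_r$ by a Sylow subgroup.
If this subgroup is not transitive, then the diagonal is equivariantly null.
If it is transitive, then $\Delta\rho$ contains $p^t$ copies of a character
pulled back from a quotient $C_p$, complementary to the diagonal. The map then
factors through cap product with $x^{p^t}$. Apply Lemma \ref{ring}(1).
\end{proof}

To pass to general spectra, we resolve by suspension spectra, as in Kuhn's
work on the Whitehead conjecture.

\begin{prop}\label{core}
Let $H$ be $m$-connected, and put $a_0=\ell(\Delta+1)$ and
$b_0=\ell(\ell+1)$. Suppose that $a_0\leq i\leq m-a_0$.
\begin{enumerate}
\item In degrees less than $2^\ell$, we have
$v^\ell E_*H\subset\varepsilon L_i(H)$.
\item In degrees less than $2^\ell-b_0\nu$, the map $\sigma^{a_0}v^{b_0}$
annihilates the kernel of $\varepsilon$ on $L_i(H)$.
\end{enumerate}
\end{prop}

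\begin{proof}
Put $Y=\Sigma^m\Omega^m\Omega^\infty H$, and form the cofiber sequence
$$F\longrightarrow\Sigma^\infty Y\longrightarrow H.$$
If $H$ is $(m+r)$-connective with $r\geq1$, then $F$ is $(m+2r)$-connective.
We induct on $n\leq\ell$, for spectra $H$ that are
$(m+2^{\ell-n})$-connective. For $n=0$, the groups in question vanish.

For (1), we show that $v^nE_*H$ lies in the image of $\varepsilon$ at level
$m-n(\Delta+1)$. Let $y\in E_*H$. By induction,
$v^{n-1}\partial y=\varepsilon\eta$ for some class $\eta$ of $F$. The image of
$\eta$ in $\Sigma^\infty Y$ lies in the kernel of $\varepsilon$. By Lemmas
\ref{susp} and \ref{exact}, the class $\sigma^{\Delta+1}v\eta$ comes from
$\Omega\Omega^\infty H$. This gives $y'$ in the image of $\varepsilon$ with
$\partial y'=v^n\partial y$. The difference $y'-v^ny$ comes from
$E_*Y=L_m(H)$, so it also lies in the image of $\varepsilon$.

For (2), we show that $(\sigma^{\Delta+1}v^{\ell+1})^n$ annihilates the
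kernel. Suppose that $\varepsilon\xi=0$. Apply the inductive hypothesis to the
image of $\xi$ in $\Sigma F$, and then Lemma \ref{exact}. We find that
$\sigma(\sigma^{\Delta+1}v^{\ell+1})^{n-1}\xi$ lifts to a class $\xi'$ of
$\Sigma^\infty Y$. Now $\varepsilon\xi'$ comes from $E_*F$. By (1), there is a
class $\eta$ of $F$, at the same level as $\xi'$, such that
$v^\ell\xi'-\eta$ lies in the kernel of $\varepsilon$. By Lemma \ref{susp},
$\sigma^\Delta v$ annihilates this difference. Since $\eta$ maps to zero in
$H$, we are done.
\end{proof}

\section{Towers}

We recall the Goodwillie tower $\{P_nS^m\}$ of an odd sphere, including the
circle. Its fibrations are principal \cite{Goo}. The following facts are due
to Arone and Mahowald \cite{AM} and to Arone and Dwyer \cite{AD}; see also
\cite{Ku3}.
\begin{enumerate}
\item The only nontrivial layers occur at $n=p^s$. This layer is
$\Omega^\infty D_s$, where $\Sigma^sD_s$ is the Steinberg summand of the Thom
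spectrum $(BC_p^{\,s})^{m\rho}$, and $\rho$ is the real regular
representation. The suspension maps are induced by zero sections.
\item We have $K_*D_s=0$ for $s>t$, and
$\Phi S^m\simeq\Phi P_{p^t}S^m$.
\end{enumerate}
For $m=1$, the spectrum $\Sigma^{s-1}D_s$ is a retract of
$\Sigma^\infty_+BC_p^{\,s}$ \cite{MP}. The representation $(m-1)\rho$ is
complex, equivariantly for $GL_s(\F_p)$. So for every odd $m$, the module
$\Lambda\wedge D_s$ is a retract of a suspension of
$\Lambda\wedge(BC_p^{\,s})_+$, with shift at most $mp^s$.

\begin{defn}
A spectrum $D$ is \emph{small} if, for $\Lambda=k$ and $\Lambda=R$, the map
$v^{2t}$ on $\Lambda\wedge D$ factors through a finite free module with
generators in degrees at most $p^{2t}$.
\end{defn}

If $D$ is small, then $v^{2t}$ annihilates the $v$-torsion of $k_*D$, and
$K_*D$ is spanned over $K_*$ by finitely many classes of $k_*D$ of degree at
most $p^{2t}$.

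\begin{lem}\label{small}
The spectra $S^0$, $ko$ and $D_s$ for $s\leq t$ are small. For $s>t$, the map
$v^{4s}$ is null on $\Lambda\wedge D_s$.
\end{lem}

\begin{proof}
Since $\Lambda$ is even, $\Lambda\wedge ko$ is a retract of
$\Lambda\wedge ku$. So the first claim follows from Lemma \ref{ring}(2) and
(3).

For any $s$, write $v^{2s}=f\circ f'$, where $f'$ maps $\Lambda\wedge D_s$ to
a finite free module. Then $\Lambda[v^{-1}]\wedge D_s$ is a retract of a
finite free $\Lambda[v^{-1}]$-module. If $s>t$, its endomorphism ring is
acyclic for every Morava $K$-theory, by Lemma \ref{ring}(4). So this module is
zero. Thus $f'\circ f$ is a matrix over $\pi_*\Lambda$ that vanishes after
inverting $v$, and hence is zero. Finally, $v^{4s}=ff'ff'$.
\end{proof}

\begin{defn}
A \emph{piece} is an $O(1)$-fold loop space of one of the following spaces:
\begin{enumerate}
\item $\Omega^\infty D$, where $D$ is $S^0$, $ko$, or $D_s$ with $s\leq t$;
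\item the fiber of $S^m\to P_{p^t}S^m$, with $m\geq3$ odd;
\item a space with $O(1)$ as a bound on the degrees of its nonzero homotopy
groups.
\end{enumerate}
Here $m=O(1)$. A piece $Z$ has an associated small spectrum $D(Z)$. This is
the appropriate desuspension of $D$ in case (1), and zero otherwise. In all
cases $K_*\Phi Z=K_*D(Z)$.

A \emph{tower} for $U$ is a sequence $U=U_r\to\dots\to U_0=*$ with $r=O(t)$,
in which $U_s=\fib(U_{s-1}\to Z_s)$ for a piece $Z_s$.
\end{defn}

\begin{lem}
The loop space of a fixed member of $\mathcal{C}$ has a tower.
\end{lem}

\begin{proof}
For $\Omega S^m$, take the loops on the Goodwillie tower as far as
$\Omega P_{p^t}S^m$. Then $\Omega S^m$ is the fiber of the connecting map from
$\Omega P_{p^t}S^m$ to a piece of type (2). The other generators of
$\mathcal{C}$ need only one step.

Now suppose that $U'$ and $U''$ have towers, and let $U'\to U''$ be a map. The
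space $\fib(U'\to U''_s)$ is the fiber of a map from
$\fib(U'\to U''_{s-1})$ to $\Omega Z''_s$. These spaces extend the tower of
$U'$ to a tower of $\fib(U'\to U'')$.
\end{proof}

\begin{prop}\label{piece}
Let $Z$ be a piece and $E$ a connective $\Lambda$-module. Suppose that
$\ell^3p^t\leq i\leq2^\ell$, and put $a=\ell^3p^t$ and $b=\ell^3i$. In degrees
at most $2^\ell$, the map
$$\varepsilon:E_*\Gamma_iZ\longrightarrow E_*D(Z)$$
has cokernel annihilated by $v^b$ and kernel annihilated by $\sigma^av^b$.
\end{prop}

\begin{proof}
Suppose first that $Z=\Omega^\infty D$. Apply Proposition \ref{core} to
$H=\tau_{>2i}D$, with $3\ell$ in place of $\ell$. The cofiber of $H\to D$ has
$2i+O(1)$ Postnikov layers, and $v$ annihilates the $E$-homology of each, by
Lemma \ref{ring}(2). So the statement holds with $a=O(\ell p^t)$ and
$b=O(i+\ell^2)$. This argument does not use that $D$ is small.

A piece of type (2) agrees, in degrees up to $2^{3\ell}$, with an iterated
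extension of loop spaces of the $\Omega^\infty D_s$, for $t<s\leq4\ell$. Apply
the previous paragraph and Lemma \ref{small} to each layer, and use Lemma
\ref{exact} to pass from one layer to the next. This multiplies both bounds by
$O(\ell)$.

For a piece of type (3), we have $\Gamma_iZ=0$.
\end{proof}

\section{A periodic class of small degree}

The goal of this section is the following theorem.

\begin{thm}\label{class}
Suppose that $U$ has a tower and that $K_*\Phi U\neq0$. Then there is a class
$\zeta\in k_*\Gamma_cU$ of degree at most $c^2$ such that
$\sigma^{c/4}v^b\zeta\neq0$ whenever this class has degree at most $c^4$.
\end{thm}

We first define natural maps $\theta_i:K_*\Phi U\to K_*\Gamma_iU$. The group
$K_*\Phi U$ is the colimit of the groups $K_*Y$ over all maps $Y\to\Phi U$
from finite spectra of type at least $t$. Choose a self-map of $Y$, of degree
$\delta>0$, that induces a power of $v$ on $K_*Y$ \cite{HS}. Then
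$[Y,\Phi U]=\operatorname{colim}_n[\Sigma^{n\delta}Y,U]$, where the terms of
the colimit are sets of maps of spaces \cite{Ku1}. For
$n\delta\geq3i+\mathrm{const}$, a map $\Sigma^{n\delta}Y\to U$ lifts to
$\Gamma_iU$ by adjunction. Pushing forward along this lift, and dividing by
the appropriate power of $v$, defines $\theta_i$.

We have $\sigma\theta_i=\theta_{i-1}$, and $\varepsilon\theta_i$ is the
identity for a piece. For fixed $z$, the class $\theta_i(z)$ has a
representative in $k_*\Gamma_iU$ whose degree is bounded by a linear function
of $i$. Here and below, ``represents'' means up to a power of $v$. The
constants in this linear function are not under control, and the next two
lemmas remove them.

\begin{lem}\label{move}
Let $U$ have a tower, let $j\geq c$, and let $j/2\leq i\leq2j$. For each
$\xi\in k_*\Gamma_iU$ of degree at most $j^4$, there is a class
$\xi'\in k_*\Gamma_{3j}U$ of degree at most $j^2$ such that $\xi$ and $\xi'$
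represent the same class of $K_*\Gamma_{i-\sqrt j}U$.
\end{lem}

\begin{proof}
We use Proposition \ref{piece} with $\ell=\lceil5\log_2j\rceil$, at levels
between $j/4$ and $4j$. Since $p^t\leq j^{1/3}$, one application lowers the
level by at most $j^{0.4}$ and raises the degree by at most $j^{1.4}$. We make
$O(t)$ applications. So in total we lose at most $\sqrt j$ levels, and the
degrees rise by at most $j^{1.5}$.

Say that two classes \emph{agree} if they become equal after lowering their
levels and multiplying by powers of $v$, within these losses. We construct by
induction a class $\xi'_s$ of $U_s$ that agrees with the image $\xi_s$ of
$\xi$. We begin with $\xi'_0=0$ at level $4j$.

The image of $\xi_{s-1}$ in $Z_s$ is zero. So $\varepsilon$ takes the image of
$\xi'_{s-1}$ in $Z_s$ to a $v$-torsion class, which $v^{2t}$ annihilates. By
Proposition \ref{piece} and Lemma \ref{exact}, after applying powers of
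$\sigma$ and $v$, the class $\xi'_{s-1}$ lifts to a class $\xi''$ of $U_s$.

Bring $\xi_s$ and $\xi''$ to a common level and degree at which their
difference vanishes in $U_{s-1}$. By Lemma \ref{exact}, one level lower the
difference comes from a class $\eta$ of $\Omega Z_s$. Since $D(\Omega Z_s)$ is
small, Proposition \ref{piece} gives a class $\eta'$ of $\Omega Z_s$, at the
level of $\xi''$ and of degree at most $2j^{1.4}$, such that
$\varepsilon\eta$ and $\varepsilon\eta'$ represent the same class of
$K_*D(\Omega Z_s)$. By the same proposition, $\eta$ and $\eta'$ agree. Multiply
one of $\xi''$ and $\eta'$ by a power of $v$ so that their degrees match, and
let $\xi'_s$ be their sum.
\end{proof}

\begin{lem}\label{periodic}
Let $U$ have a tower, and let $j=2^nc$ with $n\geq0$.
\begin{enumerate}
\item If $j/2\leq i\leq2j$, then every class of $k_*\Gamma_iU$ of degree at
most $j^4$ maps into the image of $\theta_{i-\sqrt j}$.
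\item Every class $\theta_j(z)$ has a representative in $k_*\Gamma_jU$ of
degree at most $j^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that both statements hold for $2j$. Then Lemma \ref{move} gives (1)
for $j$, because statement (1) for $2j$ applies to $\xi'$. It also gives (2)
for $j$, when applied to a representative of $\theta_{2j}(z)$. So we may fix
$t$ and $U$, and assume that $j$ is as large as we please. Statement (2) then
follows from the linear bound above, since $K_*\Phi U$ is finite dimensional
over $K_*$.

Suppose that (1) fails for infinitely many $j$, at levels $i_j$. Choose a
nonprincipal ultrafilter on these $j$. For any space $V$, consider sequences
$$\eta_j\in k_{d_j}\Gamma_{i_j-a_j}V,$$
where $a_j$ is bounded by a polynomial in $\log j$, and $d_j$ is bounded by a
polynomial in $j$ and is constant modulo $\nu$. Identify two sequences if, for
almost all $j$, they become equal after applying powers of $\sigma$ and $v$
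subject to bounds of the same kind. This defines a $\Z/\nu$-graded group
$\mathcal{T}(V)$.

By Lemma \ref{exact}, $\mathcal{T}$ takes a fibration to a sequence that is
exact in the middle. By Proposition \ref{piece}, $\varepsilon$ identifies
$\mathcal{T}(Z)$ with $K_*D(Z)$ for every piece $Z$; here we use that the
latter group is finite in each degree. The representatives of linear degree
define a natural map $K_*\Phi V\to\mathcal{T}(V)$. Indeed, two choices of
representatives are compared by a single finite diagram of finite complexes,
and the suspensions of this diagram serve for all $j$. This map is an
isomorphism for pieces.

Apply the four lemma to
$$\Omega Z_s\longrightarrow U_s\longrightarrow U_{s-1}\longrightarrow Z_s.$$
By induction, $K_*\Phi U\to\mathcal{T}(U)$ is onto. So almost all of our
counterexamples map into the image of $\theta$ after a loss of levels that is
polynomial in $\log j$. This is a contradiction.
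\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Choose $z\neq0$ in $K_*\Phi U$, and let $s$ be the least index such that $z$
is nonzero in $K_*\Phi U_s$. Then $z$ lifts to $z'\in K_*\Phi U'$, where
$U'=\fib(U\to U_{s-1})$. The image $y$ of $z'$ in $K_*D(\Omega Z_s)$ does not
come from $K_*\Phi\Omega U_{s-1}$. Both $U'$ and $\Omega U_{s-1}$ have towers.

By Lemma \ref{periodic}(2), $\theta_c(z')$ has a representative $\zeta'$ of
degree at most $c^2$. Let $\zeta$ be its image in $k_*\Gamma_cU$. Suppose that
$\sigma^{c/4}v^b\zeta=0$ in a degree at most $c^4$. Then the image of
$\sigma^{c/4}v^b\zeta'$ in $\Omega Z_s$ vanishes in $U_s$. By Lemma
\ref{exact}, one level lower it comes from $\Omega U_{s-1}$. Apply Lemma
\ref{periodic}(1) to this class, and then apply $\varepsilon$. We find that
$y$ comes from $K_*\Phi\Omega U_{s-1}$, a contradiction.
\end{proof}

\section{The two estimates}

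In this section, all degrees are less than $p^{14t}$. So we may take
$\ell=O(t)$ in Propositions \ref{core} and \ref{piece}. All levels lie between
$c/2$ and $c$.

\begin{proof}[Proof of Theorem \ref{upper}]
Let $H$ be a $2c$-connected spectrum, and let $F_i$ be the fiber of
$\varepsilon:\Gamma_i\Omega^\infty H\to H$. By the two parts of Proposition
\ref{core}, the map $\psi=\sigma^{a_0}v^{b_0+\ell}$ annihilates $E_*F_i$ for
every connective $R$-module $E$.

Our degrees stay below $(w+1)(g-2)$. In this range, $T\wedge W$ is built from
the $w+1$ modules $\bar R\wedge A(l)\wedge W$, by Theorem \ref{T}(2). Hence
$\psi^{w+1}$ annihilates $(T\wedge W)_*F_i$. It therefore annihilates the
kernel of
$$\varepsilon:(T\wedge W)_*\Gamma_i\Omega^\infty H\longrightarrow
(T\wedge W)_*H.$$

Now put $m_n=2^{n+1}c$. The Postnikov section of $U\langle m_n\rangle$ through
degree $2m_n$ lies in the stable range. So there are fibrations
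$$U\langle m_{n+1}\rangle\longrightarrow U\langle m_n\rangle\longrightarrow
\Omega^\infty H_n,$$
where $H_n$ has the homotopy groups of $U$ in degrees $m_n+1$ through $2m_n$.
Consider a class in $(T\wedge W)_*\Gamma_iU\langle m_n\rangle$ that maps to
zero in $(T\wedge W)_*H_n$. By the above and Lemma \ref{exact}, its image
under $\sigma\psi^{w+1}$ comes from $U\langle m_{n+1}\rangle$.

We have $\Gamma_cU=\Gamma_cU\langle m_0\rangle$, and after $J=O(t)$ steps the
cover is so highly connected that the group in question vanishes. So the
length of the image of $(\sigma\psi^{w+1})^J$ is at most the sum of the
lengths of $J$ groups of the form $(T\wedge W)_{d_n}H_n$. The total power of
$\sigma$ is $O(t^2p^{2t})\leq c/8$. The total power of $v$ is
$O(t^3p^t)\leq c^2/2$.

It remains to bound these lengths. The mod $p$ homologies of $y(12t)$ and of
$W$ embed in the dual Steenrod algebra, which has dimension $p^{O(t^2)}$
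through degree $p^{14t}$. Moreover, $p=0$ in $\pi_0y(12t)$. By Theorem
\ref{T}(1), the homology of $T\wedge W$ in this range, with coefficients in
any cyclic group, has length $p^{O(t^2)}$. The Postnikov towers of the $H_n$
now bound the sum by $p^{O(t^2)}r_U(p^{14t})$.
\end{proof}

To prove Theorem \ref{lower}, we need two lemmas.

\begin{lem}\label{nonzero}
There is a class $z\in\pi_*(W\wedge\Gamma_cU)$ of degree at most $c^2$ such
that
$$\sigma^av^bz\neq0\quad\text{in}\quad\bar R_*(W\wedge\Gamma_{c-a}U)$$
for all $a\leq c/4$ and $b\leq c^2$.
\end{lem}

\begin{proof}
The class $\zeta$ of Theorem \ref{class} comes from a class
$z\in\pi_*(W\wedge\Gamma_cU)$, for degree reasons. Let $Y$ be the
$(c^4/2)$-skeleton of $\Gamma_{c-a}U$. Multiplication by $v$ is injective on
$k_*Y$ in degrees above $\dim Y$. So, by Theorem \ref{class}, the class
$\sigma^a\zeta$ is not $v$-torsion in $k_*Y$. Thus $\sigma^az$, regarded as a
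map from a sphere to $W\wedge Y$, is nonzero in $K$-homology. It therefore
splits after smashing with $K$.

Since $R[v^{-1}]\wedge K\neq0$, we have $\sigma^av^bz\neq0$ in
$R_*(W\wedge Y)$ for every $b$. For $b\leq c^2$, the degree of this class is
less than both $c^4/2-1$ and $c^3\nu$. In this range we may replace $Y$ by
$\Gamma_{c-a}U$ and $R$ by $\bar R$.
\end{proof}

\begin{lem}\label{high}
Let $E$ be a connective $R$-module with no homotopy above degree $\tau$. There
are $a_1=O(t^4p^t)$ and $b_1=O(t^4c)$ such that $\sigma^{a_1}v^{b_1}$
annihilates $E_d\Gamma_iU$ for $d>\tau+p^{2t}$.
\end{lem}

\begin{proof}
If $D$ is small, then $v^{2t}$ annihilates $E_dD$ for such $d$. So Proposition
\ref{piece} proves the statement for each piece $\Omega Z_s$, with bounds
$O(t^3p^t)$ and $O(t^3c)$. Lemma \ref{exact} carries it up the $O(t)$ steps of
the tower.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
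By Theorem \ref{T}(3), there is a degree in which the generators of
$R\wedge A(w)$ span an $\F_p$-vector space $V$ of dimension at least
$p^{t^3/40}$. By Theorem \ref{T}(2), we may regard $V$ as a subgroup of
$\pi_*F^wT$. For $x\in V$, smashing with the class $z$ of Lemma \ref{nonzero}
gives
$$x\wedge z\in\pi_d(F^wT\wedge W\wedge\Gamma_cU),\qquad d\leq wg+c^2.$$
Suppose that $\sigma^av^b(x\wedge z)$ vanishes in
$\pi_*(T\wedge W\wedge\Gamma_{c-a}U)$. It suffices to show that $x=0$.

This class is the boundary of a class
$$\eta\in\pi_*\bigl((T/F^wT)\wedge W\wedge\Gamma_{c-a}U\bigr)$$
of degree greater than $w(g-2)$. The spectrum $(T/F^wT)\wedge W$ is built from
the $w$ modules $\bar R\wedge A(l)\wedge W$ with $l<w$. These have no homotopy
above degree $(w-1)g+e+c^2+1$, which is less than $w(g-2)-p^{2t}$. Applying
Lemma \ref{high} to each of them in turn gives
$(\sigma^{a_1}v^{b_1})^w\eta=0$.

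We have $wa_1\leq c/8$ and $wb_1\leq c^2/2$. Hence
$$\sigma^{a'}v^{b'}(x\wedge z)=0\quad\text{in}\quad
\pi_*(F^wT\wedge W\wedge\Gamma_{c-a'}U)$$
for some $a'\leq c/4$ and $b'\leq c^2$. Project to
$F^wT/F^{w+1}T=\bar R\wedge A(w)$. Since $R\wedge A(w)$ is free, we obtain
$$x\otimes\sigma^{a'}v^{b'}z=0\quad\text{in}\quad
H_*A(w)\otimes\bar R_*(W\wedge\Gamma_{c-a'}U).$$
By Lemma \ref{nonzero}, $x=0$.
\end{proof}

\section{Appendix}

We prove Proposition \ref{euler}. The $E$-theory of the Goodwillie tower of a
sphere is studied by Behrens and Rezk \cite{BR}, and the case $t=2$ by Wang
\cite{Wan} and Zhu \cite{Zhu}. We need only an Euler characteristic, which we
compute directly.

\begin{proof}[Proof of Proposition \ref{euler}]
Since $\Phi S^1=0$, we may compare the towers of $S^1$ and
$\Omega^{2m}S^{2m+1}$ through the stage $p^t$. Put $V=C_p^{\,s}$. By the facts
recalled in Section 7, the $E_t$-cohomology of the $s$-th layer of either
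tower is free, and is concentrated in degrees congruent to $s+1$ modulo $2$.
Under the Thom isomorphism, the map between the two is multiplication by
$e_s^m$. Here $e_s$ is the product of the Euler classes of the nontrivial
characters of $V$. We compute the valuation of the determinant of $e_s$ over
$\bar E_0$.

By \cite[Theorem C]{HKR}, after a faithfully flat extension of rational
scalars, $E_t^*(BV^\rho)$ becomes
$$\bigoplus_{\alpha:\Z_p^t\to V}
\tilde H^*\bigl((S^\rho)^{\operatorname{im}\alpha}\bigr)^V.$$
We claim that only surjective $\alpha$ contribute to the Steinberg summand.
Suppose that $V'=V/\operatorname{im}\alpha$ has rank $r\geq1$. The stabilizer
of $\alpha$ in $GL(V)$ is an extension of $GL(V')$ by a unipotent group. It
acts on the cohomology of the fixed sphere by the sign of its permutation
action on $V'$. The unipotent invariants of the Steinberg representation of
$GL(V)$ form a sum of copies of the Steinberg representation of $GL(V')$.

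If $r\geq2$, the latter is irreducible of dimension greater than one, so it
does not contain the sign character. If $r=1$ and $p$ is odd, it is trivial,
while the sign character is not. If $r=1$ and $p=2$, then $V$ reverses the
orientation of the fixed sphere, and the summand is zero. This proves the
claim.

The group $GL(V)$ acts freely on the surjections. The number of orbits is the
Gaussian binomial coefficient $\binom{t}{s}_p$, and each orbit contributes
rank $p^{s(s-1)/2}$ to the Steinberg summand. On each of these summands, $e_s$
acts by a product of $p^s-1$ nonzero $p$-torsion points of the formal group.
Over $\bar E_0$, each such point has valuation $1/(p^t-1)$. So the maps on
layers are injective with cokernels of finite length, and
$$\pm\chi(S^{2m+1})=\frac{m}{p^t-1}\sum_{s=0}^t(-1)^sp^{s(s-1)/2}
\binom{t}{s}_p(p^s-1),$$
with a sign that does not depend on $m$. Finally, we have
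$$\sum_{s=0}^t(-1)^sp^{s(s-1)/2}\binom{t}{s}_py^s=\prod_{i=0}^{t-1}(1-p^iy).$$
Evaluating this at $y=p$ and at $y=1$ shows that the sum above equals
$\prod_{i=1}^t(1-p^i)$.
\end{proof}

\end{document}
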